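\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Well approximable numbers in self-similar sets with overlaps}
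\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff dimension of the set of points of irrationality exponent $v$ in an arbitrary self-similar set $K\subset\R$ of positive dimension, for $v$ close to $2$. It equals $\dim_H K+2/v-1$, the value predicted by Bugeaud and Durand for the middle-third Cantor set. No separation is assumed, exact overlaps are allowed, and the range of $v$ depends only on a lower bound for $\dim_H K$. This extends work of Chen and of He and Liao on separated systems.
\end{abstract}

\maketitle

\section{Introduction}

By the Jarn\'ik--Besicovitch theorem, the real numbers $z$ whose irrationality exponent $\mu(z)$ is at least $v\ge2$ form a set of Hausdorff dimension $2/v$. Mahler \cite{Ma} asked how well the points of the middle-third Cantor set can be approximated by rationals. The dimensional form of his question is to compute $\dim_H\{z\in K:\mu(z)\ge v\}$ for a fractal $K$ of dimension $\delta$. For the Cantor set, Levesley, Salp and Velani \cite{LSV} obtained the lower bound $\delta/v$, and Bugeaud and Durand \cite{BD} conjectured the value $\max\{\delta+2/v-1,\ \delta/v\}$. The second term comes from the rationals lying in the Cantor set. The first one dominates near $v=2$ and makes sense for every self-similar set.

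Lower bounds for such limsup sets usually come from a mass transference principle \cite{BV}. Daviaud \cite{D1,D2} showed how to run this method on attractors with overlaps. One bounds from below the essential Hausdorff content of the target inside every small copy of the attractor, which requires no separation between the copies. The full dimension of the attractor is then reached through strongly separated subsystems, and the matching upper bound comes from a count of cylinders. In \cite{D2} the targets are centered on an orbit of the system. We apply this scheme to the rational numbers, which have no such invariance.

Let $f_1,\dots,f_N$ be any contracting similarities of $\R$, and assume that their attractor $K$ has positive dimension. We prove that
\begin{equation}\label{eq:main}
\dim_H\{z\in K:\mu(z)\ge v\}=\dim_H K+\frac2v-1\qquad(2<v\le v_0),
\end{equation}
where $v_0>2$ depends only on a lower bound for $\dim_H K$. Thus, near the Dirichlet exponent, the codimensions of $K$ and of $\{\mu\ge v\}$ add up, whatever the overlaps and the arithmetic of the system.

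Formula \eqref{eq:main} was first studied for certain missing digit sets by Fourier analysis \cite{Yu,CVY}. B\'enard, He and Zhang \cite{BHZ1,BHZ2} then proved Khintchine's theorem for all self-similar measures by means of an effective equidistribution theorem. Under the open set condition, Chen \cite{Ch} deduced upper and lower bounds for the left side of \eqref{eq:main}. He and Liao \cite{HL1} obtained \eqref{eq:main} near $v=2$ for sufficiently thick sets, and returned to the problem in every dimension in \cite{HL2}. These are the closest earlier works, and we claim no novelty for \eqref{eq:main} when $K$ is a fixed set satisfying the open set condition. To our knowledge, the formula was not known for general overlapping systems, although Khintchine's theorem holds for them. Nor do we know of an earlier range of validity that depends only on the dimension.

The overlapping case does not follow from the separated one. Upper bounds are not inherited from subsystems. For lower bounds one needs a whole sequence of subsystems, and the rate in \cite{BHZ1} depends on the measure, so the admissible ranges of $v$ might shrink to nothing. Our main tool is therefore Theorem \ref{thm:equi}, a uniform equidistribution theorem in which self-similarity is replaced by independence and by non-concentration at one scale. The upper bound also uses the recent proof of the exact overlaps conjecture on the line \cite{OAI,KK}.

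\section{Definitions and main statements}

We first fix notation. The closed ball with center $z$ and radius $r$ is $B(z,r)$, and $N_r(E)$ is the least number of balls of radius $r$ needed to cover $E$. The $s$-dimensional Hausdorff content is $\mathcal H^s_\infty$. We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\begin{definition}
Let $f_i(z)=r_iz+b_i$, $1\le i\le N$, with $b_i\in\R$ and $0<|r_i|<1$. The unique non-empty compact set $K$ such that $K=\bigcup_if_i(K)$ is called a \emph{self-similar set}. We denote by $\Gamma$ the semigroup of maps generated by the $f_i$.
\end{definition}

\begin{definition}
The \emph{irrationality exponent} $\mu(z)$ of an irrational number $z$ is the supremum of the $v$ for which $|z-p/q|<q^{-v}$ has infinitely many solutions $(p,q)\in\Z\times\N$. For rational $z$ we set $\mu(z)=\infty$.
\end{definition}

The main theorem contains \eqref{eq:main} as the case of the identity map.

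\begin{theorem}\label{thm:main}
For every $\delta_0\in(0,1]$ there exists $v_0>2$ with the following property. Let $K\subset\R$ be a self-similar set with $\dim_HK\ge\delta_0$, let $2<v\le v_0$, and let $(h_i)_{i\ge1}$ be affine bijections of $\R$. Then the sets
\[
\{z\in K:\mu(h_i(z))\ge v\text{ for all }i\}\quad\text{and}\quad\{z\in K:\mu(h_i(z))=v\text{ for all }i\}
\]
both have Hausdorff dimension $\dim_HK+2/v-1$.
\end{theorem}

\begin{remark}
The number $v_0$ has to depend on $\delta_0$, since the formula is negative when $v>2/(1-\dim_HK)$. We do not compute $v_0$, and we do not address the Bugeaud--Durand conjecture for large $v$.
\end{remark}

Let $X=\SL_2(\R)/\SL_2(\Z)$ be the space of unimodular lattices of $\R^2$, with its Haar probability measure $m_X$. It carries the distance induced by a right-invariant Riemannian metric on $\SL_2(\R)$. For $x\in X$, let $\hgt(x)$ be the inverse of the Euclidean length of a shortest non-zero vector of $x$. For $\phi:X\to\R$, let $\|\phi\|=\sup|\phi|+\mathrm{Lip}(\phi)$. Put
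\[
a(t)=\begin{pmatrix}t^{1/2}&0\\0&t^{-1/2}\end{pmatrix},\qquad u(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix}.
\]

\begin{definition}\label{def:adm}
Let $\kappa\in(0,1)$, $A\ge1$ and $R\ge2$. A sequence $(s_j)$ of independent random variables, each taking finitely many values in $[-A,A]$, is \emph{$(\kappa,A,R)$-admissible} if
\[
\PP(|s_j-z|\le1/R)\le R^{-\kappa}\qquad\text{for all $j$ and all }z\in\R.
\]
The associated walk started at $x\in X$ is given by $Y_0=x$ and $Y_n=a(R)u(s_n)Y_{n-1}$, that is,
\[
Y_n=a(R^n)\,u\Big(\sum_{j=1}^nR^{1-j}s_j\Big)x.
\]
\end{definition}

By \cite[Theorem B]{BHZ1}, if $z$ follows a self-similar measure, then $a(t)u(z)x$ equidistributes at a rate $t^{-c}$, where $c>0$ depends on the measure. We complement this as follows.

\begin{theorem}\label{thm:equi}
For every $\kappa\in(0,1)$ there exists an integer $J=J(\kappa)\ge1$ with the following property. Let $A\ge1$, and let $R$ be large enough in terms of $\kappa$ and $A$. Then, for every $(\kappa,A,R)$-admissible sequence, every $x\in X$ with $\hgt(x)\le R$ and every bounded Lipschitz function $\phi$,
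\[
\Big|\EE\,\phi(Y_J)-\int\phi\,dm_X\Big|\le R^{-1}\|\phi\|.
\]
\end{theorem}

Section \ref{sec:mtp} contains the counting, content and transference estimates. Theorem \ref{thm:main} is deduced from them in Section \ref{sec:main}. Theorem \ref{thm:equi} is proved in Section \ref{sec:equi}, which uses nothing from Section \ref{sec:mtp} except \S\ref{sec:walk} up to Lemma \ref{lem:walk}.

\section{Mass transference principle and self-similar sets}\label{sec:mtp}

Throughout Sections \ref{sec:mtp} and \ref{sec:main}, $K$ is a self-similar set and $\delta=\dim_HK\ge\delta_0$. We set
\begin{equation}\label{eq:const}
\kappa=\frac{\delta_0}5,\qquad\beta=\frac\kappa2,\qquad J=J(\kappa),\qquad\gamma_0=\frac{\beta}{10J}.
\end{equation}
We fix $A\ge1$ such that every $f_i$ maps $I=[-A,A]$ into itself. Then $K\subset I$, and $f(0)\in I$ for all $f\in\Gamma$.

\subsection{Geometric and dimensional properties of overlapping systems}

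For a word $w=w_1\cdots w_\ell$, put $f_w=f_{w_1}\circ\dots\circ f_{w_\ell}$ and let $w|_j$ be the prefix of length $j$. The \emph{type} $\bn(w)\in\Z_{\ge0}^N$ counts the occurrences of each letter. For a type $\bn$, write
\[
|\bn|=\sum_in_i,\qquad r^{\bn}=\prod_ir_i^{n_i},\qquad\Gamma(\bn)=\{f_w:\bn(w)=\bn\}.
\]
The last set is a set of maps, so exact overlaps are counted only once. For $R\ge2$, let $\mathcal T_R$ be the set of types such that $\min_i|r_i|/R<|r^{\bn}|\le1/R$. Then $\#\mathcal T_R=R^{o(1)}$ as $R\to\infty$, and
\begin{equation}\label{eq:cut}
K=\bigcup_{\bn\in\mathcal T_R}\ \bigcup_{f\in\Gamma(\bn)}f(K).
\end{equation}

A \emph{separated subsystem} is a finite set $\cF\subset\Gamma$ of maps with a common ratio $\rho\in(0,1)$ such that the intervals $f(I)$, $f\in\cF$, are pairwise disjoint. Its dimension is $\log\#\cF/\log(1/\rho)$. The next lemma is standard; see \cite{PS}.

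\begin{lemma}\label{lem:sub}
There are separated subsystems whose dimensions tend to $\delta$.
\end{lemma}

\begin{proof}
In each $\Gamma(\bn)$, $\bn\in\mathcal T_R$, choose a maximal family for which the intervals $f(I)$ are disjoint. By \eqref{eq:cut}, the tripled intervals cover $K$. Since $N_{1/R}(K)\ge R^{\delta-o(1)}$, one of these families has at least $R^{\delta-o(1)}$ elements. The compositions of two of its maps form a separated subsystem. Its dimension is at least $\delta-o(1)$, and at most $\delta$ because its attractor lies in $K$.
\end{proof}

To count all cylinders we use two results. The first is a special case of the dimension formula proved in \cite{OAI} and \cite{KK}.

\begin{theorem}[\cite{OAI,KK}]\label{thm:eoc}
If $M\ge2$ similarities of $\R$ with the same ratio $\rho$, $0<|\rho|<1$, freely generate a semigroup, then their attractor has dimension $\min\{1,\log M/\log(1/|\rho|)\}$.
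\end{theorem}

The second is the product formula, with the Northcott property, for finitely generated fields. It is due to Moriwaki; see \cite[Chapter 3]{CM} for the language used here.

\begin{theorem}[\cite{Mo}]\label{thm:pf}
Let $F$ be a finitely generated extension of $\mathbb Q$. There is a family of absolute values $|\cdot|_\omega$ on $F$, indexed by a measure space, with the following properties. For each $y\in F^*$, the function $\omega\mapsto\log|y|_\omega$ is integrable and has integral $0$. For each $C$, only finitely many $y\in F^*$ satisfy $\int\log^+|y|_\omega\,d\omega\le C$.
\end{theorem}

The following count is only a tool for us. Separation through the product formula goes back to Garsia \cite{Ga}, and for a class of algebraic systems the statement is contained in \cite[Theorem 1.3]{BF}.

\begin{proposition}\label{prop:count}
If $\delta<1$, then $\#\Gamma(\bn)\le|r^{\bn}|^{-\delta-o(1)}$ as $|\bn|\to\infty$.
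\end{proposition}

\begin{proof}
Put $\chi(\bn)=-\log|r^{\bn}|\asymp|\bn|$ and $s^*=\limsup_{|\bn|\to\infty}\log\#\Gamma(\bn)/\chi(\bn)$. We may assume $s^*>0$, and we must show that $s^*\le\delta$.

\emph{Step 1: words with steady letter frequencies.} Call a sequence of types $(\bn_k)$ \emph{optimal} if $|\bn_k|\to\infty$ and $\log\#\Gamma(\bn_k)/\chi(\bn_k)\to s^*$. The limits of $\bn_k/|\bn_k|$ along optimal sequences form a non-empty compact set $\mathcal C$. Choose $\bp\in\mathcal C$ of maximal Euclidean norm, and an optimal sequence with $\bn_k/\ell_k\to\bp$, where $\ell_k=|\bn_k|$.

Fix an integer $M$. Represent each element of $\Gamma(\bn_k)$ by one word of type $\bn_k$, and cut these words at fixed places into $M$ pieces of length $\ell_k/M+O(1)$. A proportion $\ell_k^{-O(1)}$ of the words have pieces of the same types $\bn_{k,1},\dots,\bn_{k,M}$. Hence
\[
\prod_j\#\Gamma(\bn_{k,j})\ge\ell_k^{-O(1)}\#\Gamma(\bn_k).
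\]
As $\chi$ is additive, each sequence $(\bn_{k,j})_k$ is optimal. Along a subsequence, the directions of these types converge to $M$ points of $\mathcal C$ whose mean is $\bp$. By strict convexity of the norm, they all equal $\bp$.

Now let $M\to\infty$ along a diagonal subsequence. We obtain sets $W_k$ of words of type $\bn_k$, representing distinct maps, such that $\log\#W_k=(s^*+o(1))\chi(\bn_k)$ and
\begin{equation}\label{eq:straight}
\bn(w|_j)=j\bp+o(\ell_k)\qquad\text{uniformly for }w\in W_k,\ 0\le j\le\ell_k.
\end{equation}

\emph{Step 2: a short gap makes the system free.} Fix $\theta>0$, and a word $e_k$ of type $\lfloor\theta\ell_k\bp\rfloor$, with integer parts taken coordinatewise. The maps $f_w\circ f_{e_k}$, $w\in W_k$, have a common ratio $\rho$. We claim that they generate freely when $k$ is large. If not, there is a relation
\begin{equation}\label{eq:rel}
d_0+\rho d_1+\dots+\rho^nd_n=0,\qquad d_0\ne0,
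\end{equation}
where each $d_j$ is of the form $f_w(0)-f_{w'}(0)$ with $w,w'\in W_k$.

Apply Theorem \ref{thm:pf} to the field generated by the $r_i$ and the $b_i$. Put $C_\omega=\max(1,|2|_\omega)$, so that $|y+y'|_\omega\le C_\omega\max(|y|_\omega,|y'|_\omega)$. The functions
\[
\psi(\omega)=\sum_ip_i\log|r_i|_\omega,\qquad L(\omega)=\log C_\omega+\sum_i\big(\big|\log|r_i|_\omega\big|+\log^+|b_i|_\omega\big)
\]
are integrable, and $\int\psi=0$. If $\psi$ vanished almost everywhere, the infinitely many numbers $r^{\lfloor j\bp\rfloor}$, $j\ge1$, would all satisfy $\int\log^+|r^{\lfloor j\bp\rfloor}|_\omega\,d\omega\le\int L$, which is impossible. So the positive and negative parts of $\psi$ satisfy $\int\psi^+=\int\psi^->0$.

Write $\ell=\ell_k$. We have $f_w(0)=\sum_{j<\ell}r^{\bn(w|_j)}b_{w_{j+1}}$. Hence \eqref{eq:straight} gives
\[
\log|d_j|_\omega\le\ell\psi^+(\omega)+o(\ell)L(\omega),\qquad\log|\rho|_\omega=(1+\theta)\ell\psi(\omega)+o(\ell)L(\omega),
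\]
where the terms $o(\ell)$ are uniform in $\omega$. If $|\rho|_\omega\le1/C_\omega$, an induction on the number of terms gives $|\sum_{j\ge1}\rho^{j-1}d_j|_\omega\le C_\omega\max_j|d_j|_\omega$. Then \eqref{eq:rel} yields $|d_0|_\omega\le|\rho|_\omega C_\omega\max_j|d_j|_\omega$. If $|\rho|_\omega>1/C_\omega$, then $\min(0,\log|\rho|_\omega)\ge-L(\omega)$. In both cases,
\[
\log|d_0|_\omega\le\min(0,\log|\rho|_\omega)+\ell\psi^++o(\ell)L\le\ell\psi^+-(1+\theta)\ell\psi^-+o(\ell)L.
\]
Integration gives $0\le-\theta\ell\int\psi^-+o(\ell)$, which fails for large $k$. This proves the claim.

The attractor of this free system lies in $K$, and $\log(1/|\rho|)=(1+\theta+o(1))\chi(\bn_k)$. Theorem \ref{thm:eoc} gives $\delta\ge\min\{1,s^*/(1+\theta)\}$. Since $\delta<1$ and $\theta$ is arbitrary, $s^*\le\delta$.
\end{proof}

\subsection{Random walks on the space of lattices}\label{sec:walk}

We use the following standard facts.
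\begin{itemize}
\item The function $\log\hgt$ is Lipschitz, and $\hgt(gx)\le\|g^{-1}\|\hgt(x)$. The map $x\mapsto gx$ is $O(\|g\|^2)$-Lipschitz.
\item The injectivity radius at $x$ is $\gtrsim\hgt(x)^{-2}$.
\item For $H\ge1$, $m_X(\hgt\ge H)=\frac3\pi H^{-2}$.
\end{itemize}
Since $a(t)u(z)=u(t(z-z'))a(t)u(z')$, we have
\begin{equation}\label{eq:stab}
\hgt(a(t)u(z)x)\asymp\hgt(a(t)u(z')x)\qquad\text{if }|z-z'|\lesssim1/t.
\end{equation}
We also use Dani's correspondence \cite{Dani}, in the form
\begin{equation}\label{eq:dani}
\gamma_x(z):=\limsup_{t\to\infty}\frac{2\log\hgt(a(t)u(z)x)}{\log t},\qquad\gamma_{\Z^2}(z)=1-\frac2{\mu(z)}.
\end{equation}
The last identity is read off from $a(t)u(z)(-p,q)=(t^{1/2}(qz-p),t^{-1/2}q)$.

The next lemma holds for any $\kappa\in(0,1)$ and $A\ge1$, with $\beta=\kappa/2$. Its second part is a Margulis inequality, as in \cite{EMM,BHZ1}.

\begin{lemma}\label{lem:walk}
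Let $(s_j)$ be $(\kappa,A,R)$-admissible.
\begin{enumerate}
\item Let $S=\sum_{j=1}^mR^{1-j}s_{i+j}$ with $i\ge0$. Then $|S|\le2A$, and
\[
\PP(|S-z|\le r)\le(4A)^m(Rr)^\kappa\qquad(z\in\R,\ r\ge R^{-m}).
\]
\item If $R$ is large enough in terms of $\kappa$ and $A$, then for all $n\ge0$ and $x\in X$,
\[
\EE\hgt(Y_n)^\beta\le R^{7\beta}\big(1+R^{-\beta n/8}\hgt(x)^\beta\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $1\le l\le m$. If $|S-z|\le R^{-l}$, then for each $j\le l$ the variable $s_{i+j}$ lies within $(2A+1)/R$ of a point determined by $z$ and the preceding variables. Each of these $l$ events has conditional probability at most $4AR^{-\kappa}$. For $r\le1/R$, take the largest $l\le m$ with $r\le R^{-l}$. For $r>1/R$ the bound is trivial.

(2) Four consecutive steps multiply the lattice by $g=a(R^4)u(S)$, and $\|g^{\pm1}\|\lesssim R^2$. For a unit vector $e=(e_1,e_2)$,
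\[
\|ge\|\ge R^2\max(|e_1+Se_2|,R^{-4}|e_2|).
\]
If $|e_2|\le1/(8A)$, this is $\gtrsim R^2$. Otherwise it is $\gtrsim R^2\max(|S-z|,R^{-4})$ with $z=-e_1/e_2$. By (1) and $\beta<\kappa$, we have $\EE\max(|S-z|,R^{-4})^{-\beta}\lesssim R^\beta$. Therefore $\EE\|ge\|^{-\beta}\lesssim R^{-\beta}$.

If $\hgt(y)\ge R^3$, then $g$ sends a shortest vector of $y$ to a primitive vector of length less than $1$, which must be a shortest vector of $gy$. If $\hgt(y)<R^3$, then $\hgt(gy)\lesssim R^5$. Hence, for large $R$,
\[
\EE\hgt(gy)^\beta\le R^{-\beta/2}\hgt(y)^\beta+O(R^{5\beta}).
\]
Iterate this $\lfloor n/4\rfloor$ times. The remaining steps, at most three, multiply the height by $O(R^{3/2})$.
\end{proof}

\begin{corollary}\label{cor:cusp}
In the setting of Theorem \ref{thm:equi}, $\PP(\hgt(Y_J)\ge H)\asymp H^{-2}$ for $1\le H\le R^{1/3}$, with absolute constants.
\end{corollary}

\begin{proof}
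There are functions $\phi_\pm$ of $\log\hgt$, of norm $O(1)$, such that
\[
\mathbf 1_{\hgt\ge2H}\le\phi_-\le\mathbf 1_{\hgt\ge H}\le\phi_+\le\mathbf 1_{\hgt\ge H/2}.
\]
Apply Theorem \ref{thm:equi} to them, and note that $R^{-1}=o(H^{-2})$.
\end{proof}

\subsection{Essential content of the well approximable points}

The point of the next statement is that $\gamma_0$ does not depend on the subsystem, and that $C$ does not depend on the lattice.

\begin{proposition}\label{prop:content}
Let $\cF$ be a separated subsystem of ratio $\rho$ and dimension $\delta'>\kappa$. Let $0<\gamma\le\gamma_0$ and $0<s<\delta'-\gamma$. There exists $C\ge1$ with the following property. For every $x\in X$ and every $n$ large enough in terms of $x$, there is a probability measure $\lambda$ on the compositions of $n$ maps of $\cF$ such that:
\begin{enumerate}
\item $\hgt\big(a(\rho^{-n})u(f(0))x\big)\ge\rho^{-n\gamma/2}$ for $\lambda$-almost every $f$;
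\item $\lambda\{f:|f(0)-z|\le r\}\le Cr^s$ for all $z\in\R$ and $r\ge\rho^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Implicit constants may depend on $\cF$, $\gamma$ and $s$, but not on $x$ or $n$. Let $\varphi_1,\varphi_2,\dots$ be independent and uniformly distributed in $\cF$. The lattices
\[
Z_j=a(\rho^{-j})\,u\big(\varphi_1\circ\dots\circ\varphi_j(0)\big)\,Z_0
\]
form a Markov chain, whose law is denoted by $\PP_y$ when $Z_0=y$.

By separation, a ball of radius $\rho^j$ meets $O(1)$ of the images of $I$ under compositions of $j$ maps of $\cF$. So, for large $m$, grouping the steps $m$ at a time produces a $(\kappa,A,\rho^{-m})$-admissible sequence. Write $T=\rho^{-\ell}$. A bounded number of initial steps changes the height by a bounded factor. Hence Corollary \ref{cor:cusp}, with $m=\lfloor\ell/J\rfloor$, gives for large $\ell$
\begin{equation}\label{eq:E}
\PP_y(\hgt(Z_\ell)\ge H)\asymp H^{-2}\qquad\text{if }\hgt(y)\le T^{1/(2J)}\text{ and }1\le H\le T^{1/(4J)}.
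\end{equation}
Lemma \ref{lem:walk}(2), with $m$ large and fixed, gives for all $\ell$ and $y$
\begin{equation}\label{eq:M}
\EE_y\hgt(Z_\ell)^\beta\lesssim1+T^{-\beta/8}\hgt(y)^\beta.
\end{equation}

Put $t=\rho^{-n}$ and $h=t^{\gamma/2}$. By \eqref{eq:const}, $nh\le t^{\beta/(8J)}$ for large $n$. Set
\[
H_j=t^{1/(4J)}\quad(0\le j\le n/2),\qquad H_j=nh\quad(n/2<j\le n),
\]
and consider the event
\[
\mathcal E=\{\hgt(Z_n)\ge h,\ \text{ and }\hgt(Z_j)\le H_j\text{ for all }j\le n\}.
\]
By \eqref{eq:E}, $\PP_x(\hgt(Z_n)\ge h)\asymp t^{-\gamma}$. By \eqref{eq:M}, the probability that $\hgt(Z_j)>H_j$ for some $j\le n/2$ is $O_x(nt^{-\beta/(4J)})$. By \eqref{eq:E}, the corresponding probability for $j>n/2$ is $O(n(nh)^{-2})$. Both are $o(t^{-\gamma})$, so $\PP_x(\mathcal E)\gtrsim t^{-\gamma}$ for large $n$.

Let $\lambda$ be the law of $\varphi_1\circ\dots\circ\varphi_n$ conditioned on $\mathcal E$. Then (1) holds. To prove (2), fix values of $\varphi_1,\dots,\varphi_j$, and let $\pi$ be their probability given $\mathcal E$. They determine $y=Z_j$. If $\pi>0$, then $\hgt(y)\le H_j$, and the Markov property gives
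\[
\pi\lesssim\rho^{j\delta'}\,t^{\gamma}\,\PP_y(\hgt(Z_{n-j})\ge h).
\]
Put $T=\rho^{j-n}$. We distinguish two cases.

If $T\ge t^{\beta/2}$, then $H_j\le T^{1/(2J)}$ and $h\le T^{1/(4J)}$. So \eqref{eq:E} applies and gives $\pi\lesssim\rho^{j\delta'}$.

If $T<t^{\beta/2}$, then $j>n/2$. Using \eqref{eq:M} and $\gamma\le\beta/8$, we get
\[
\PP_y(\hgt(Z_{n-j})\ge h)\lesssim h^{-\beta}\big(1+T^{-\beta/8}(nh)^\beta\big)\le t^{-\gamma\beta/2}+nT^{-\beta/8}\lesssim nT^{-\gamma}.
\]
Hence $\pi\lesssim j\rho^{j(\delta'-\gamma)}$.

In both cases $\pi\lesssim\rho^{js}$, and (2) follows by separation.
\end{proof}

\begin{remark}
Let $\sigma$ be the uniform self-similar measure of $\cF$. The measure $\sum_f\lambda(f)\,\sigma\circ f^{-1}$ is absolutely continuous with respect to $\sigma$, and it gives mass $O(r^s)$ to balls of radius $r$. So Proposition \ref{prop:content} bounds from below the $s$-dimensional $\sigma$-essential content, in the sense of \cite{D1,D2}, of the union of the cylinders satisfying (1). Changing $x$ amounts to changing the copy of $K$ in which one works.
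\end{remark}

\subsection{A ubiquity result without separation}

We now turn content estimates in every copy into a dimension bound, following the principle of \cite{D1,D2}. We include the proof because the subsystem changes from one generation to the next.

\begin{proposition}\label{prop:mtp}
Let $U_k\subset\R$, $C_k\ge1$, $\rho_k\in(0,1)$ and $s_k>0$ be given for $k\ge1$, with $s_k\to s>0$. Suppose that for every $k$, every $f\in\Gamma\cup\{\mathrm{id}\}$ of positive ratio, and every large $n$, there is a finitely supported probability measure $\lambda$ on the elements of $\Gamma$ of ratio $\rho_k^n$ such that:
\begin{enumerate}
\item $f\circ f'(K)\subset U_k$ for $\lambda$-almost every $f'$;
\item $\lambda\{f':|f'(0)-z|\le r\}\le C_kr^{s_k}$ for all $z\in\R$ and $r\ge\rho_k^n$.
\end{enumerate}
Then a compact subset of $K\cap\bigcap_kU_k$ carries a probability measure $\nu$ such that $\nu(B(z,r))\le r^{s-o(1)}$ as $r\to0$, uniformly in $z$.
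\end{proposition}

\begin{proof}
We construct random maps $F_k$, taking finitely many values, with deterministic ratios $\tau_k$. Start from $F_0=\mathrm{id}$ and $\tau_0=1$. Choose $n_k$ so large that the hypothesis applies to every value of $F_{k-1}$, and that $\tau_k=\tau_{k-1}\rho_k^{n_k}$ satisfies
\[
\max(\tau_{k-1}^{-1},C_k,C_{k+1})\le\tau_k^{-1/k}.
\]
Given $F_{k-1}$, draw $f'$ from the corresponding measure $\lambda$ and put $F_k=F_{k-1}\circ f'$.

The sets $F_k(K)$ decrease to a random point $\xi$, whose law is $\nu$. By (1), the support of $\nu$ lies in $K\cap\bigcap_kU_k$. Also $|\xi-F_k(0)|\le A\tau_k$.

Let $\tau_k\le r<\tau_{k-1}$. If $|\xi-z|\le r$, then $|F_{k-1}(0)-z|\le2A\tau_{k-1}$ and $|F_k(0)-z|\le2Ar$. Applying (2) in generations $k-1$ and $k$, we obtain
\[
\nu(B(z,r))\le C_{k-1}\Big(\frac{2A\tau_{k-1}}{\tau_{k-2}}\Big)^{s_{k-1}}C_k\Big(\frac{2Ar}{\tau_{k-1}}\Big)^{s_k}\le\tau_{k-1}^{\,s-o(1)}\Big(\frac r{\tau_{k-1}}\Big)^{s_k}\le r^{s-o(1)}.\qedhere
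\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We take $v_0=2/(1-\gamma_0)$. By \eqref{eq:dani}, the condition $\mu(z)\ge v$ reads $\gamma_{\Z^2}(z)\ge\gamma$, where $\gamma=1-2/v$. The expected dimension is $\delta-\gamma$.

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
For $0<\gamma\le2\gamma_0$, we have $\dim_H\{z\in K:\gamma_{\Z^2}(z)\ge\gamma\}\le\delta-\gamma$.
\end{lemma}

\begin{proof}
For $\delta=1$ this follows from the Jarn\'ik--Besicovitch theorem, so assume $\delta<1$. It is enough to treat the strict inequality $\gamma_{\Z^2}(z)>\gamma$, and then to apply the result to smaller values of $\gamma$. Such a point $z$ belongs to
\[
E_R=\{z\in K:\hgt(a(R^J)u(z)\Z^2)\ge R^{J\gamma/2}\}
\]
for infinitely many $R\in\{2^m:m\ge1\}$. Fix $s\in(\delta-\gamma,\delta)$. By the Borel--Cantelli lemma for Hausdorff content, it suffices to prove that $\mathcal H^s_\infty(E_R)\le R^{-c}$ for some $c>0$ and all large $R$.

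By Proposition \ref{prop:count}, $\#\Gamma(\bn)\le R^{\delta+o(1)}$ for $\bn\in\mathcal T_R$. By \eqref{eq:cut}, $K$ is the union of the sets $\varphi_1\circ\dots\circ\varphi_J(K)$, where $\varphi_j\in\Gamma(\bn_j)$ and $\bn_j\in\mathcal T_R$.

\emph{Removing the clusters.} Call $f\in\Gamma(\bn)$ \emph{crowded} if more than $R^{\delta/2}$ maps $f'\in\Gamma(\bn)$ satisfy $|f'(0)-f(0)|\le1/R$. The images of $K$ under the crowded maps are covered by $R^{\delta/2+o(1)}$ intervals of length $O(1/R)$. Let $\Gamma'(\bn)$ be the set of maps which are not crowded if there are at least $R^{3\delta/4}$ of them, and let $\Gamma'(\bn)=\emptyset$ otherwise. Then the sets $f(K)$, for $f\in\Gamma(\bn)\setminus\Gamma'(\bn)$ and $\bn\in\mathcal T_R$, are covered by $R^{3\delta/4+o(1)}$ intervals of length $O(1/R)$.

Consequently, the pieces for which $\varphi_j\notin\Gamma'(\bn_j)$ are covered by $R^{j\delta-\delta/4+o(1)}$ intervals of length $O(R^{-j})$. Summing over $j\le J$, their contribution to $\mathcal H^s_\infty$ is at most $R^{J\gamma-\delta/4+o(1)}$. This is a negative power of $R$, since $J\gamma\le\beta/5<\delta/4$.

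\emph{The remaining pieces.} Fix $\bn_1,\dots,\bn_J$ such that all the $\Gamma'(\bn_j)$ are non-empty. Draw the $\varphi_j$ independently and uniformly in these sets. Then
\[
\varphi_1\circ\dots\circ\varphi_J(0)=\sum_{j=1}^JR^{1-j}s_j,\qquad s_j=R^{j-1}r^{\bn_1+\dots+\bn_{j-1}}\varphi_j(0).
\]
The factor in front of $\varphi_j(0)$ is deterministic, and its modulus lies in $[\min_i|r_i|^J,1]$. Hence $|s_j|\le A$ and $\PP(|s_j-z|\le1/R)\lesssim R^{\delta/2-3\delta/4}$. For large $R$, the sequence $(s_j)$ is therefore $(\kappa,A,R)$-admissible.

If $\varphi_1\circ\dots\circ\varphi_J(K)$ meets $E_R$, then \eqref{eq:stab} gives $\hgt(Y_J)\gtrsim R^{J\gamma/2}$ for the walk started at $\Z^2$. By Corollary \ref{cor:cusp}, this has probability $O(R^{-J\gamma})$. There are $R^{o(1)}$ choices of types, so at most $R^{J(\delta-\gamma)+o(1)}$ of the remaining pieces meet $E_R$. Each has diameter $O(R^{-J})$, and together they contribute at most $R^{J(\delta-\gamma-s)+o(1)}$. This is again a negative power of $R$.
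\end{proof}

Each $h_i(K)$ is a self-similar set of dimension $\delta$. So Lemma \ref{lem:upper} also gives
\begin{equation}\label{eq:upperh}
\dim_H\{z\in K:\gamma_{\Z^2}(h_i(z))\ge\gamma\}\le\delta-\gamma\qquad(0<\gamma\le2\gamma_0).
\end{equation}
This is the upper bound in Theorem \ref{thm:main}.

\subsection{The lower bound}

Let $0<\gamma\le\gamma_0$. Since $\mu(-z)=\mu(z)$, we may assume that $h_i(z)=c_iz+d_i$ with $c_i>0$. Put $x_i=a(1/c_i)u(d_i)\Z^2$. Then $a(t)u(h_i(z))\Z^2=a(c_it)u(z)x_i$, and so $\gamma_{\Z^2}(h_i(z))=\gamma_{x_i}(z)$.

Let $(i(k))_{k\ge1}$ take every value infinitely often, and define
\[
U_k=\{z\in\R:\hgt(a(T)u(z)x_{i(k)})\ge T^{(\gamma-1/k)/2}\text{ for some }T\ge k\}.
\]
On $\bigcap_kU_k$ we have $\gamma_{x_i}\ge\gamma$ for all $i$. By Lemma \ref{lem:sub}, there are separated subsystems $\cF_k$, with ratios $\rho_k$ and dimensions $\delta_k>\kappa$, such that $\delta_k\to\delta$. Choose $s_k\in(0,\delta_k-\gamma)$ with $s_k\to\delta-\gamma$, and let $C_k$ be the constant given by Proposition \ref{prop:content}.

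We check the hypotheses of Proposition \ref{prop:mtp}. Let $f(z)=rz+b$ with $r>0$. Apply Proposition \ref{prop:content} to $\cF_k$ and to $x=a(1/r)u(b)x_{i(k)}$. The resulting measure $\lambda$ satisfies condition (2). With $T=1/(r\rho_k^n)$,
\[
a(T)u(f\circ f'(0))x_{i(k)}=a(\rho_k^{-n})u(f'(0))x.
\]
By \eqref{eq:stab}, for $\lambda$-almost every $f'$, all $z\in f\circ f'(K)$ satisfy $\hgt(a(T)u(z)x_{i(k)})\gtrsim(rT)^{\gamma/2}$. This gives condition (1) for large $n$.

We obtain a probability measure $\nu$ on $K\cap\bigcap_kU_k$ which vanishes on every set of Hausdorff dimension less than $\delta-\gamma$. By \eqref{eq:upperh}, $\nu\{\gamma_{x_i}\ge\gamma'\}=0$ for all $i$ and all $\gamma'\in(\gamma,2\gamma_0]$. Hence $\nu$-almost every $z$ satisfies $\gamma_{x_i}(z)=\gamma$, that is $\mu(h_i(z))=v$, for all $i$. The set of these points has dimension at least $\delta-\gamma$. \qed

\section{Proof of Theorem \ref{thm:equi}}\label{sec:equi}

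We follow the three phases of B\'enard, He and Zhang \cite{BHZ1}: the walk acquires positive dimension, this dimension increases up to $3$, and mixing finishes the proof. The second phase rests on the multislicing idea of B\'enard and He \cite{BH}. We use it only at scales where a linear version suffices, and we prove that version below. What has to be checked is that all exponents depend on $\kappa$ alone.

In this section $\kappa\in(0,1)$ is arbitrary and $\beta=\kappa/2$.

\subsection{Projection estimates}

Identify $\R^3$ with the space of real polynomials $P$ of degree at most $2$ in a variable $\zeta$. Put
\[
\pi_s^1P=P(s),\qquad\pi_s^2P=(P(s),P'(s)).
\]
The kernel of $\pi_s^2$ is spanned by $(\zeta-s)^2$. In this subsection, all subsets of $\R^3$ and all measures on $\R^3$ lie in $B(0,A)$. The letter $\sigma$ denotes a finitely supported probability measure on $[-A,A]$ such that
\begin{equation}\label{eq:nc}
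\sigma(B(z,r))\le\Delta^{-\eps}r^\kappa\qquad(z\in\R,\ r\ge\Delta).
\end{equation}
The scale $\Delta$ is small in terms of all other parameters, including $A$. No exponent depends on $A$.

We need the following case of He's extension of Bourgain's projection theorem \cite{Bo}.

\begin{theorem}[{\cite[Theorem 1]{He}}]\label{thm:he}
Given $\alpha\in(0,3)$ and $\kappa'>0$, there exists $\eps_0>0$ such that the following holds for small $\Delta$. Let $\cB\subset\R^3$ be $\Delta$-separated with $\#\cB\ge\Delta^{-\alpha+\eps_0}$, and let $\varsigma$ be a probability measure on the unit sphere. Assume that, for all $r\ge\Delta$, all $P$ and all unit vectors $W$,
\[
\#(\cB\cap B(P,r))\le\Delta^{-\eps_0}r^{\kappa'}\#\cB,\qquad\varsigma\{e:|\langle e,W\rangle|\le r\}\le\Delta^{-\eps_0}r^{\kappa'}.
\]
Then, outside a set of directions $e$ of $\varsigma$-measure at most $\Delta^{\eps_0}$, every $\cB'\subset\cB$ with $\#\cB'\ge\Delta^{\eps_0}\#\cB$ satisfies $N_\Delta(\mathrm{proj}_{e^\perp}\cB')\ge\Delta^{-2\alpha/3-\eps_0}$.
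\end{theorem}

We also need an elementary bound without gain, of a kind used in \cite{He,BH}.

\begin{lemma}\label{lem:subcrit}
There exists $C=C(\kappa)$ with the following property. Let $0<\eps\le\kappa/8$, assume \eqref{eq:nc}, let $i\in\{1,2\}$, and let $\cA\subset\R^3$ be non-empty and $\Delta$-separated. Then, outside a set of $s$ of $\sigma$-measure at most $\Delta^\eps$, every $\cA'\subset\cA$ with $\#\cA'\ge\Delta^\eps\#\cA$ satisfies
\[
N_\Delta(\pi_s^i\cA')\ge\Delta^{C\eps}(\#\cA)^{i/3}.
\]
\end{lemma}

\begin{proof}
Suppose that the exceptional set $\Sigma$ has measure greater than $\Delta^\eps$, and choose an offending subset $\cA_s$ for each $s\in\Sigma$. By Jensen's inequality,
\[
\int_{\Sigma^3}\#(\cA_{s_1}\cap\cA_{s_2}\cap\cA_{s_3})\,d\sigma^{\otimes3}\ge\Delta^{6\eps}\#\cA.
\]
By \eqref{eq:nc}, the triples having two entries within $\Delta^{8\eps/\kappa}$ of each other contribute at most $3\Delta^{7\eps}\#\cA$. So for some $\Delta^{8\eps/\kappa}$-separated triple, the intersection $\cA^*$ has at least $\frac12\Delta^{6\eps}\#\cA$ points.

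By the Vandermonde determinant, the coordinates $(P(s_j))_{j\le3}$ distort distances by at most $\Delta^{-O_\kappa(\eps)}$. The same is true of the coordinates in the basis $((\zeta-s_j)^2)_{j\le3}$. The product bound in the first system and the Loomis--Whitney inequality in the second give, for $i=1$ and $i=2$ respectively,
\[
(\#\cA^*)^i\le\Delta^{-O_\kappa(\eps)}\prod_{j=1}^3N_\Delta(\pi^i_{s_j}\cA^*).
\]
This is a contradiction if $C$ is large.
\end{proof}

An \emph{$s$-box} is a set of the form $\{P:|P(s)-c|\le\Delta^2,\ |P'(s)-c'|\le\Delta\}$.

\begin{lemma}\label{lem:slice}
For every $\alpha\in(0,3)$ there exists $\eps=\eps(\alpha,\kappa)>0$ such that the following holds for small $\Delta$. Assume \eqref{eq:nc}. Let $\nu$ be a measure on $\R^3$, of total mass $M>0$, such that
\[
\nu(B(P,r))\le\Delta^{-\eps}r^\alpha\qquad(P\in\R^3,\ \Delta^2\le r\le1).
\]
For each $s$, let $E_s$ be a union of at most $M\Delta^{-\alpha-\eps}$ $s$-boxes. Then $\int\nu(E_s)\,d\sigma(s)\le\Delta^\eps M$.
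\end{lemma}

\begin{proof}
Suppose not. Write $a\preceq b$ if $a\le\Delta^{-C\eps}b$ for some $C=C(\kappa)$, and $a\approx b$ if $a\preceq b\preceq a$. Changing $\Delta$ by a bounded factor, we may use nested grids of \emph{big} cubes of side $\Delta$ and \emph{small} cubes of side $\Delta^2$.

The small cubes of mass less than $\Delta^7M$ have total mass $O(\Delta M)$. Sort the others dyadically by their mass, and then by the number of cubes of the same class in their big cube. This gives $O(\log^2(1/\Delta))$ classes, and one of them contributes $\succeq M$ to the integral. Say that it occupies $N_1$ big cubes, each containing between $N_2$ and $2N_2$ of its small cubes, and that these have mass between $w$ and $2w$.

Let $\cA$ and $\cB$ be the sets of centers of these small and big cubes. Let $\cA_s\subset\cA$ correspond to the small cubes that meet $E_s$. Then $wN_1N_2\approx M$ and $\int\#\cA_s\,d\sigma\succeq\#\cA$. The hypothesis on $\nu$ gives $M\preceq1$, $wN_2\preceq\Delta^\alpha$ and $w\preceq\Delta^{2\alpha}$. Hence
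\begin{equation}\label{eq:N}
N_1\succeq M\Delta^{-\alpha},\qquad N_1N_2\succeq M\Delta^{-2\alpha}.
\end{equation}

Choose $s$ according to $\sigma$, and a big cube $Q$ of the class uniformly. With probability $\succeq1$ we have $\#(\cA_s\cap Q)\succeq N_2$. Apply Lemma \ref{lem:subcrit} to each set $\cA\cap Q$, rescaled by $1/\Delta$, with $i=1$ and with a large multiple of $\eps$. It follows that, still with probability $\succeq1$,
\begin{equation}\label{eq:good}
N_{\Delta^2}\big(\pi_s^1(\cA_s\cap Q)\big)\succeq N_2^{1/3}.
\end{equation}
Let $\cB_s$ be the set of centers of the cubes $Q$ satisfying \eqref{eq:good}. There is a set $\Sigma$ with $\sigma(\Sigma)\succeq1$ such that $\#\cB_s\succeq N_1$ for all $s\in\Sigma$.

The set $\cA_s$ is covered by $O(M\Delta^{-\alpha-\eps})$ $s$-boxes. Among the cubes satisfying \eqref{eq:good}, one can select $\gtrsim N_\Delta(\pi_s^2\cB_s)$ such that no $s$-box meets two of them. Each selected cube meets $\succeq N_2^{1/3}$ boxes of the cover. Together with \eqref{eq:N}, this gives
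\begin{equation}\label{eq:tubes}
N_\Delta(\pi_s^2\cB_s)\preceq M\Delta^{-\alpha}N_2^{-1/3}\preceq M^{2/3}\Delta^{-\alpha/3}N_1^{1/3}\qquad(s\in\Sigma).
\end{equation}
By Lemma \ref{lem:subcrit} with $i=2$, the left side is $\succeq N_1^{2/3}$ for some $s\in\Sigma$. Hence $N_1\preceq M^2\Delta^{-\alpha}$. Comparing with \eqref{eq:N} and $M\preceq1$, we find that $M\approx1$ and $N_1\approx\Delta^{-\alpha}$.

Each big cube of the class thus has mass $\succeq1/N_1$. Therefore $\#(\cB\cap B(P,r))\preceq r^\alpha\#\cB$ for $r\ge\Delta$. Let $e_s$ be the unit vector in the direction of $(\zeta-s)^2$. For a unit vector $W$, the function $s\mapsto\langle(\zeta-s)^2,W\rangle$ is a polynomial of degree at most $2$ and of norm $\asymp1$. So $\{s\in[-A,A]:|\langle e_s,W\rangle|\le r\}$ lies in two intervals of length $O(r^{1/2})$, and has $\sigma$-measure $\preceq r^{\kappa/2}$.

Apply Theorem \ref{thm:he} with $\kappa'=\min(\alpha,\kappa/2)$. If $\eps$ is small enough in terms of $\eps_0$ and $\kappa$, we get $N_\Delta(\pi_s^2\cB_s)\gtrsim\Delta^{-2\alpha/3-\eps_0}$ for some $s\in\Sigma$. But \eqref{eq:tubes} now reads $N_\Delta(\pi_s^2\cB_s)\preceq\Delta^{-2\alpha/3}$, a contradiction for small $\eps$.
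\end{proof}

\subsection{Dimension of the walk}

From now on $(s_j)$ is $(\kappa,A,R)$-admissible and $\hgt(x)\le R$. Implicit constants, and the threshold above which $R$ is called large, may depend on $\kappa$, $A$ and the integers $k,m,n$ below. They never depend on the sequence or on $x$. Lemma \ref{lem:walk}(2) gives
\begin{equation}\label{eq:tail}
\PP(\hgt(Y_n)>R^j)\le2R^{\beta(8-j)}\qquad(n\ge0,\ j>0).
\end{equation}
For $m\le n$ we write $Y_n=g_SY_{n-m}$, where $g_s=a(R^m)u(s)$. The variable $S$ is independent of $Y_{n-m}$ and satisfies Lemma \ref{lem:walk}(1). The maps $g_s^{\pm1}$, $|s|\le2A$, are $O(R^m)$-Lipschitz.

\begin{definition}
We say that $\mathcal P(\alpha)$ holds if there are $\eta,C,k_0>0$, depending only on $\kappa$ and $\alpha$, with the following property. For all $A\ge1$, all integers $k\ge k_0$ and $n\ge Ck$, and all large $R$,
\[
\PP(Y_n\in E)\le R^{-\eta k}\qquad\text{whenever }E\subset X\text{ and }N_{R^{-k}}(E)\le R^{\alpha k}.
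\]
\end{definition}

\begin{lemma}\label{lem:init}
$\mathcal P(\kappa/8)$ holds.
\end{lemma}

\begin{proof}
Let $n\ge k$ and $m=\lfloor k/2\rfloor$. By \eqref{eq:tail}, we may discard the event $\hgt(Y_{n-m})>R^{\kappa k/16}$. Condition on $Y_{n-m}=y$. The injectivity radius at $u(s)y$ is then $\gtrsim R^{-\kappa k/8}$ for $|s|\le2A$.

Let $B$ be a ball of radius $R^{-k}$. If $g_sy$ and $g_{s'}y$ lie in $B$, then $u(s)y$ and $u(s')y$ are at distance $O(R^{-m})$. So either $|s-s'|\lesssim R^{-m}$ or $|s-s'|\gtrsim R^{-\kappa k/8}$. Thus $\{s\in[-2A,2A]:g_sy\in B\}$ is covered by $O(R^{\kappa k/8})$ intervals of length $O(R^{-m})$. By Lemma \ref{lem:walk}(1), it contains $S$ with probability $O(R^{\kappa k/8+\kappa(1-m)})$. Summing over $R^{\kappa k/8}$ balls gives $O(R^{\kappa(2-k/4)})$.
\end{proof}

\begin{proposition}\label{prop:boot}
$\mathcal P(\alpha)$ holds for every $\alpha<3$.
\end{proposition}

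\begin{proof}
The property is monotone in $\alpha$. Suppose that the supremum $\alpha$ of the exponents for which it holds is less than $3$. By Lemma \ref{lem:init}, $\alpha>0$. Let $\eps$ be given by Lemma \ref{lem:slice}, and put $\theta=\min(\eps/100,\alpha/4)$. Let $\eta$ and $C$ be the constants of $\mathcal P(\alpha-\theta)$. We prove $\mathcal P(\alpha+\theta)$, which is a contradiction.

Let $k$ be large and $n\ge(2C+1)k$. Put
\[
m=\lfloor k/3\rfloor,\qquad\Delta=R^{-m},\qquad r_1=R^{m-k}\le\Delta^2.
\]
Let $\nu$ be the law of $Y_{n-m}$ and $\sigma$ the law of $S$. By Lemma \ref{lem:walk}(1), $\sigma$ satisfies \eqref{eq:nc} when $k$ is large.

\emph{Step 1: regularization.} For each integer $j\in[k-m,k+m]$, consider the points $y$ such that $\nu(B(y,R^{-j}))\ge R^{-(\alpha-2\theta)j}$. They are covered by $O(R^{(\alpha-2\theta)j})$ balls of radius $R^{-j}$, so by $\mathcal P(\alpha-\theta)$ they have $\nu$-measure at most $R^{-\eta j}$. Remove all these points, together with the points of height greater than $R^{k/8}$, and let $\nu'$ be the restriction of $\nu$ to the rest. By \eqref{eq:tail}, the removed mass is $O(R^{-\eta k/2}+R^{\beta(8-k/8)})$. Moreover,
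\begin{equation}\label{eq:frost}
\nu'(B(y,r))\lesssim(Rr)^{\alpha-2\theta}\qquad(y\in X,\ r_1\Delta^2\le r\lesssim r_1).
\end{equation}

\emph{Step 2: localization.} Choose a maximal $r_1$-separated set of points $y_D$ in the finite support of $\nu'$, and partition this support into cells $D\subset B(y_D,r_1)$. Let $E$ be a union of at most $R^{(\alpha+\theta)k}$ balls $B$ of radius $R^{-k}$. Each set $g_s^{-1}B$ has diameter $O(r_1)$, so it meets $O(1)$ cells.

Let $n_D(s)$ be the number of these balls for which $g_s^{-1}B$ meets $D$. Call the pair $(s,D)$ \emph{regular} if
\[
n_D(s)\le R^{(\alpha+2\theta)k}\nu'(D).
\]
Since $\sum_Dn_D(s)\lesssim R^{(\alpha+\theta)k}$, for each $s$ the cells that are not regular have total mass $O(R^{-\theta k})$.

\emph{Step 3: linearization.} Fix a cell $D$. The injectivity radius at $y_D$ is $\gtrsim R^{-k/4}$, which is much larger than $r_1$. Write the points of $D$ as $\exp(r_1V)y_D$, with $V\in\mathfrak{sl}_2(\R)$ and $\|V\|\lesssim1$. We identify
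\[
V=\begin{pmatrix}p&q\\q'&-p\end{pmatrix}\qquad\text{with the polynomial}\qquad P_V(\zeta)=q-2p\zeta-q'\zeta^2.
\]
The upper right entry of $\Ad(u(s))V$ is then $P_V(s)$, and its upper left entry is $-P_V'(s)/2$.

Suppose that two points of $D$, with coordinates $V$ and $V'$, are sent by $g_s$ into the same ball $B$. Their images differ by $\exp(W)$ with $\|W\|\lesssim R^{-k}$, and $\|\Ad(g_s^{-1})W\|\lesssim r_1$. By injectivity,
\[
\exp(r_1V')=\exp(\Ad(g_s^{-1})W)\exp(r_1V).
\]
The Baker--Campbell--Hausdorff formula gives
\[
\Ad(u(s))(V'-V)=r_1^{-1}\Ad(a(R^{-m}))W+O(r_1).
\]
Hence $|P_{V'-V}(s)|\lesssim\Delta^2$ and $|P'_{V'-V}(s)|\lesssim\Delta$. In these coordinates, $D\cap g_s^{-1}B$ is therefore covered by $O(1)$ $s$-boxes.

Let $\widetilde\nu$ be the measure $r_1^{-\alpha}\nu'|_D$, read in the coordinate $P_V$. Its mass is $M=r_1^{-\alpha}\nu'(D)$. By \eqref{eq:frost}, for $\Delta^2\le r\le1$,
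\[
\widetilde\nu(B(P,r))\lesssim R^{3+4\theta k}r^\alpha,
\]
which is at most $\Delta^{-\eps}r^\alpha$ for large $k$ and $R$. If $(s,D)$ is regular, then $D\cap g_s^{-1}E$ is covered by $O(R^{2\theta k}M\Delta^{-\alpha})\le M\Delta^{-\alpha-\eps}$ $s$-boxes. Apply Lemma \ref{lem:slice}, with $A$ enlarged if necessary and with $E_s=\emptyset$ when $(s,D)$ is not regular. This gives
\[
\int_{\{s:(s,D)\text{ regular}\}}\nu'(D\cap g_s^{-1}E)\,d\sigma(s)\le\Delta^\eps\nu'(D).
\]
Summing over $D$ and adding the discarded masses, we conclude that
\[
\PP(Y_n\in E)\lesssim R^{-\eta k/2}+R^{\beta(8-k/8)}+R^{-\theta k}+R^{-\eps m}.
\]
This proves $\mathcal P(\alpha+\theta)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:equi}}

We use the polynomial mixing of the horocycle flow \cite{Ra}: there exists $c>0$ such that every bounded Lipschitz function $\phi$ of mean zero satisfies
\[
\Big|\int\phi(u(z)y)\phi(y)\,dm_X(y)\Big|\lesssim(1+|z|)^{-c}\|\phi\|^2.
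\]
We may assume $c\le\kappa$. It suffices to show that $|\EE\phi(Y_J)|\le R^{-1}/2$ when $\phi$ has mean zero and $\|\phi\|\le1$.

Let $\eta$ and $C$ be the constants of $\mathcal P(3-c/10)$. Take a large integer $m$, and put
\[
k=2m,\qquad t=R^m,\qquad J=\lceil Ck\rceil+m.
\]
Write $Y_J=g_SY_{J-m}$ and $\Phi(y)=\EE\,\phi(g_Sy)$. Let $S'$ be an independent copy of $S$. Since $g_Sg_{S'}^{-1}=u(t(S-S'))$, mixing and Lemma \ref{lem:walk}(1) give
\[
\int\Phi^2\,dm_X\lesssim\EE(1+t|S-S'|)^{-c}\le t^{-c/2}+\PP(|S-S'|\le t^{-1/2})\lesssim Rt^{-c/2}.
\]
Consider
\[
E=\{y:|\Phi(y)|\ge2t^{-c/8},\ \hgt(y)\le R^{k/8}\}.
\]
The function $\Phi$ is $O(t)$-Lipschitz and $R^{-k}=t^{-2}$. So $|\Phi|\ge t^{-c/8}$ on every ball of radius $R^{-k}/3$ centered in $E$, and such a ball has measure $\asymp R^{-3k}$. By Chebyshev's inequality, for large $m$ and $R$,
\[
N_{R^{-k}}(E)\lesssim R^{3k}\cdot Rt^{-c/4}=R^{(3-c/8)k+1},\qquad\text{hence}\qquad N_{R^{-k}}(E)\le R^{(3-c/10)k}.
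\]
Property $\mathcal P(3-c/10)$ and \eqref{eq:tail} now yield
\[
|\EE\phi(Y_J)|=|\EE\Phi(Y_{J-m})|\le2R^{-cm/8}+R^{-\eta k}+2R^{\beta(8-k/8)}.
\]
Fix $m$, in terms of $\kappa$ only, so large that the three exponents are at most $-2$. Then $J$ depends only on $\kappa$, and the right side is at most $R^{-1}/2$ for large $R$. \qed

\end{document}
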